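# Each Nested Sum Costs One Exponential: The Decision Problem for Presburger Arithmetic with Unbounded Sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of Presburger arithmetic extended with the counting quantifier, the Kleene star, or both. All three theories are Tower-complete. In particular, Presburger arithmetic with counting, known to be decidable since 1966, has no elementary decision procedure. For each fixed $k$, the sentences that nest these operators at most $k$ deep form a complete problem for alternating $(k+2)$-fold exponential time with polynomially many alternations.

We also settle the open problem of Elad, Rain, Immerman, Kovács and Sagiv on Sum Logic, by showing that it is undecidable with a single balance function. Finally, we prove that its decidable pointwise fragment is maximal: adding a Presburger relation between the balances of two addresses either adds no expressive power or causes undecidability.

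## 1. Introduction

Elad et al. [8] asked how far automated reasoning about linear arithmetic extends to unbounded sums, such as the total of all balances in a smart contract. We study three standard ways of adding such sums.

### 1.1 The logics

Numeric variables range over $\mathbb N=\{0,1,\dots\}$. Presburger formulas are built from linear inequalities, with integer coefficients in binary, by Boolean connectives and quantifiers. For $S\subseteq\mathbb N^d$, let $S^*$ be the set of finite sums of elements of $S$, allowing repetitions and the empty sum. A *linear set* has the form $b+W^*$ with $W$ finite. The Presburger-definable sets are exactly the finite unions of linear sets [10].

**Counting.** The formula $z=\#y\,\varphi(\bar x,y)$ says that exactly $z$ numbers $y$ satisfy $\varphi(\bar x,y)$. It sums a definable $0/1$-valued function.

**Star.** The formula $\bar z\in\{\bar y:\varphi(\bar y)\}^*$ says that $\bar z$ is a sum of solutions of $\varphi$. Here $\varphi$ has no free variables other than $\bar y$.

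These two operators may be combined freely with connectives and quantifiers. The *depth* of a formula is their maximal nesting. Ordinary quantifiers do not contribute to depth.

**Sum Logic (SL)** [8]. A structure has a finite set of addresses, some of them named by constants. It has balance functions $b_1,\dots,b_m$ from addresses to $\mathbb N$, numeric constants $c_1,c_2,\dots$, and sum constants $s_j=\sum_\alpha b_j(\alpha)$. Sentences are universal and quantify only over addresses. They may use numerals, equality, $+$ and $\le$.

The star is the simplest case of SL: the sentence $\forall\alpha\,\varphi(b_1(\alpha),\dots,b_m(\alpha))$ permits exactly the sum vectors in $\{\bar y:\varphi(\bar y)\}^*$.

### 1.2 Previous results

Put $E_0(n)=n$ and $E_{h+1}(n)=2^{E_h(n)}$. Let $\mathcal A_h$ be the class of problems decidable by alternating Turing machines in time $E_h(n^{O(1)})$ with $n^{O(1)}$ alternations. It lies between $h$-NEXPTIME and $h$-EXPSPACE. The class Tower consists of the problems decidable in time $E_{e(n)}(1)$ for an elementary function $e$. Completeness for Tower refers to elementary reductions [20].

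*Presburger arithmetic* is $\mathcal A_2$-complete. This is due to Berman [3], building on Fischer and Rabin [9].

*Counting* preserves decidability, as shown by Apelt [1] and Schweikardt [21]. Chistikov, Haase and Mansutti [5] gave a procedure whose running time is a tower of linear height. They called the existence of an elementary procedure "wide open" and noted that no lower bound beyond Berman's was known. Elementary bounds were known for restricted forms, such as counting up to explicit thresholds or modulo explicit numbers [5, 12].

*Stars* preserve decidability by [10]. The existential fragment is NP-complete without nesting (Piskac and Kuncak [18]). Haase and Zetzsche [11] proved that it is NP-complete at each fixed depth and NEXPTIME-complete in general. For the full theory we know of no earlier lower bound beyond Berman's.

*Sum Logic* was shown in [8] to be decidable with one balance function and neither $+$ nor $\le$, and undecidable with three balance functions. The case of two functions was left open. Raya [19] observed that sharing a numeric parameter between summands can encode multiplication.

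### 1.3 New results

**Theorem A.** Consider Presburger arithmetic with counting, with stars, or with both.

1. For every fixed $k\ge0$, truth of sentences of depth at most $k$ is $\mathcal A_{k+2}$-complete under polynomial-time many-one reductions.
2. Without a bound on depth, truth is Tower-complete. In particular, it is not elementary.

The lower bounds for stars use only stars in dimension three.

The case $k=0$ is Berman's theorem. To our knowledge, the other completeness statements are all new.

The theorem also holds for the Härtig quantifier ("equally many $y$ satisfy $\varphi$ and $\psi$"), for the quantifier $\exists^{\ge z}y$, and for counting over $\mathbb Z$. The evident translations between these variants preserve depth and increase length by a factor of at most $2^{O(k)}$.

We obtain two further consequences. Counting and stars cannot be eliminated with an elementary increase in formula length (Corollary 9). Also, by the reductions in both directions of Decker et al. [6], model checking their counting temporal logic CLTL on flat Kripke structures is Tower-complete.

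**Theorem B.** Consider SL with one balance function.

1. For every recursively enumerable $X\subseteq\mathbb N^d$, there is a sentence such that the values of $(c_1,\dots,c_d)$ in its models are exactly the elements of $X$. Hence satisfiability is undecidable.
2. If either $+$ or $\le$ is omitted, satisfiability is decidable.

Part 1 answers the two-function question of [8]. Since finite models can be enumerated, it also shows that no effective sound proof system refutes all unsatisfiable one-function sentences. We do not classify the fragments that have several functions but omit $+$ or $\le$.

The last result explains why the star is the natural decidable core of SL. *Pointwise SL* has any number of balance functions and three kinds of atoms:

- equalities between addresses;
- Presburger formulas applied to the balances of a single address;
- Presburger formulas applied to numeric constants, sums and balances of named addresses.

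It contains the verification conditions for minting and transferring in [8]. For a Presburger relation $R\subseteq\mathbb N^p\times\mathbb N^q$, let $\mathrm{SL}(R)$ also allow atoms that apply $R$ to $p$ balances of one address and $q$ balances of another.

**Theorem C.** Satisfiability for $\mathrm{SL}(R)$ is decidable if and only if $R$ is a finite union of products $X\times Y$ of Presburger sets. In that case $\mathrm{SL}(R)$ is no more expressive than pointwise SL.

## 2. The lower bounds in Theorem A

A *multiplier of range $A$* is a formula $\mu(r,z,u)$ that defines
$$\{(r,z,u): r\le A,\ u=rz\}.$$
The factor $z$ is unbounded. The condition $r\le A$ is expressed by $\mu(r,0,0)$.

Fischer and Rabin use Chinese remaindering to pass from a multiplier to arithmetic on exponentially larger numbers. Their step cannot be repeated, because both factors of the resulting multiplication are bounded. Our main observation is that one level of summation makes one factor unbounded again.

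The first two lemmas follow the method of [9].

**Lemma 1.** A multiplier of depth $0$ and range at least $E_2(n)$ can be constructed in time $n^{O(1)}$.

*Proof.* A multiplier of range $2$ is a disjunction of three cases. Given a multiplier $\mu$ of range $A$, the condition
$$\exists p,q,t\le A\ \big(r=pq+t\ \wedge\ u=p(qz)+tz\big)$$
defines a multiplier of range $A^2+A$. With existential variables for the products, it uses a conjunction $\bigwedge_{i=1}^4\mu(\bar v_i)$. Replace this conjunction by
$$\forall\bar v\,\Big(\bigvee_{i=1}^4\bar v=\bar v_i\ \to\ \mu(\bar v)\Big),$$
which mentions $\mu$ once. Iterate $n$ times. ∎

For a multiplier of range $A\ge2$, put
$$L=\operatorname{lcm}(1,\dots,A),\qquad B=\lfloor\sqrt{L-1}\rfloor .$$

**Lemma 2.** The relations $x\equiv_L y$, $\ x<L$, $\ x\le B$, and $(x,y\le B\wedge z=xy)$ are first-order definable from $\mu$, by formulas independent of $A$.

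*Proof.* For $1\le r\le A$, the congruence $x\equiv_r y$ is expressed by
$$\exists z,u\,\big(\mu(r,z,u)\wedge(x=y+u\vee y=x+u)\big).$$
Quantifying universally over these $r$ defines $x\equiv_L y$. We have $x<L$ exactly when no $y$ with $0<y\le x$ satisfies $y\equiv_L0$.

Next, $xy\equiv_L z$ holds exactly when, for every $1\le r\le A$,
$$\exists t<r\ \exists u\,\big(t\equiv_r x\ \wedge\ \mu(t,y,u)\ \wedge\ u\equiv_r z\big).$$
So the function $xy\bmod L$ is definable. It equals $xy$ when $x,y\le B$.

Finally, $B$ is the least $y$ with $(y^2\bmod L)+2y+1\ge L$, because the left side equals $(y+1)^2$ for all $y\le B$. ∎

**Lemma 3 (the exponential step).** Let $\mu$ be a multiplier of range $A\ge2$. Substituting $\mu$ into a fixed formula, with depth increasing by at most one, gives

- (a) a multiplier of range $L$, using counting;
- (b) a multiplier of range $B-1$, using a star in dimension three.

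*Proof.* (a) Let $\mu'(r,z,u)$ say that $r\le L$ and that there is $w\equiv_L0$ with
$$z=\#y\,(y<w\wedge y\equiv_L0),\qquad u=\#y\,(y<w\wedge\exists t<r\ \,y\equiv_L t).$$
The first equation forces $w=Lz$. Each of the $z$ blocks of length $L$ below $w$ contributes $r$ to the second count. Hence $u=rz$.

(b) By Lemma 2, the set $P=\{(1,x,x^2):x\le B\}$ is definable. For $z\ge1$, define the partial function
$$F(z,u)=\min\{q:(z,u,q)\in P^*\}.$$
It is first-order definable from $P^*$, and it is defined exactly when $u\le Bz$. Its value is the least sum of squares of $z$ integers in $[0,B]$ whose sum is $u$.

If two of these integers differ by at least two, moving a unit from the larger to the smaller decreases the sum of squares. So at the minimum they differ by at most one. This gives
$$F(z,rz+j)=zr^2+j(2r+1)\qquad(0\le r<B,\ 0\le j\le z).$$
Therefore
$$F(z,u+1)-F(z,u)=2\lfloor u/z\rfloor+1\qquad(u<Bz).$$
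For $r<B$ and $z\ge1$, the product $rz$ is thus the least $u$ at which this difference is defined and equals $2r+1$. That is a first-order condition. For $r<B$ and $z=0$, require $u=0$. ∎

The densities of periodic sets, which drive part (a), were identified in [5] as the obstacle to an elementary analysis of quantifier elimination. Lemma 3 turns that obstacle into a lower bound for all algorithms.

**Proposition 4.** Given $k\ge0$ and $n\ge1$, one can construct in time $2^{O(k)}n^{O(1)}$ formulas of depth at most $k$ that define an interval $[0,B]$, with $B\ge E_{k+3}(n)$, and multiplication on it. Either operator alone suffices.

*Proof.* Nair [16] proved that $\operatorname{lcm}(1,\dots,A)\ge2^A$ for $A\ge7$. So if $A\ge4m$ and $m\ge3$, then
$$L\ \ge\ B-1\ \ge\ 2^{A/2}-2\ \ge\ 4\cdot2^m. \tag{1}$$
Start with a multiplier of range at least $E_2(n+1)\ge4E_2(n)$. By (1), applying Lemma 3 $k$ times gives range at least $4E_{k+2}(n)$. Each application makes a bounded number of copies of the previous formula. Now apply Lemma 2, and use (1) once more. ∎

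It remains to encode computations. This is standard and follows [3].

**Lemma 5.** Fix a one-tape alternating Turing machine. There is a constant $c$ with the following property. Suppose that on input $w$ all paths halt within $T>|w|$ steps and make at most $q$ alternations. From $w$ and $q$ one can construct, in time $(|w|+q)^{O(1)}$, a sentence $\psi$ such that for every $B\ge2^{cT^2}$,
$$([0,B],\le,+,\times)\models\psi\iff\text{the machine accepts }w.$$
Here $+$ and $\times$ are ternary relations.

*Proof.* The predicate "bit $i$ of $X$ is $1$" is first-order definable in these structures, uniformly in $B$ [13, Theorem 1.17].

Code a configuration by a number with a fixed number of bits per cell. Put the leftmost cell in the least significant position, and code blanks by zeros. The successor relation between configurations is local, so a fixed formula defines it. Fixed formulas also recognize halting, accepting, existential and universal configurations.

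Let $\mathrm{Phase}(C,C')$ say that some number, cut into rows of equal length, lists successive configurations from $C$ to $C'$, and that $C'$ is the first of them that halts or differs in mode from $C$. If $C$ is halting, this means $C'=C$. Every witness describes an actual computation segment. Every such segment starting at a configuration reachable on $w$ has a witness of $O(T^2)$ bits.

A formula of polynomial length specifies the initial configuration $C_0$, which we may assume is existential. Acceptance is then expressed by
$$\exists C_1\Big(\mathrm{Phase}(C_0,C_1)\wedge\forall C_2\big(\mathrm{Phase}(C_1,C_2)\to\cdots\mathrm{Accept}(C_{q+1})\big)\Big).\qquad∎$$

**Proof of hardness.** A language in $\mathcal A_{k+2}$ has a one-tape machine with time bound $T=E_{k+2}(p(|w|))$ and at most $p(|w|)$ alternations, for some polynomial $p$. Apply Proposition 4 with $n=p(|w|)+O(1)$, chosen so that $B\ge2^{cT^2}$. Relativize the sentence $\psi$ of Lemma 5 to $[0,B]$, and substitute the definition of multiplication. The result has depth at most $k$. For fixed $k$, it is constructed in polynomial time.

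For a language decidable in time $E_{e(|w|)}(1)$ with $e$ elementary, do the same with $k=e(|w|)$ and $n$ a sufficiently large constant. This reduction takes elementary time. ∎

## 3. The upper bounds in Theorem A

We must show that each level of depth costs only one exponential, however many ordinary quantifiers separate the levels. To do so, we track coefficients separately from constants and moduli.

Let $a,M\ge1$ be integers. Call $S\subseteq\mathbb N^d$ *$(a,M)$-simple* if it is a Boolean combination of

- inequalities $u\cdot x\le c$ with integer data, $\|u\|_\infty\le a$ and $|c|\le M$;
- congruences $x_i\equiv r\pmod M$.

Such a set is also $(a',M')$-simple whenever $a\le a'$ and $M\mid M'$. In particular, a Boolean combination of an $(a,M)$-simple set and an $(a',M')$-simple set is $(\max(a,a'),MM')$-simple.

### 3.1 The effect of one operator

Fix an $(a,M)$-simple set $S\subseteq\mathbb N^d$ with $d\ge1$, and put
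$$Q=M\cdot a!,\qquad N=2Q.$$
Write points as $(x,y)$ with $y\in\mathbb N$, and let $S_x=\{y:(x,y)\in S\}$.

A *cut* is a function
$$\beta(x)=\Big\lfloor\frac{u\cdot x+c}{v}\Big\rfloor,\qquad \|u\|_\infty\le a,\quad 1\le v\le a,\quad |c|\le M+a,$$
with integer data. There are at most $(2aM)^{O(d)}$ cuts, and the zero function is one of them. Each inequality defining $S$ is equivalent to $y<\beta(x)$, to $y\ge\beta(x)$, or to $\beta(x)\ge0$, for some cut $\beta$. We use two facts.

**(F1)** Fix $x$. Let $0=\beta_0<\dots<\beta_t$ be the distinct nonnegative values of the cuts, and put $\beta_{t+1}=\infty$. On each interval $[\beta_j,\beta_{j+1})$, membership in $S_x$ depends only on $y\bmod M$. Hence $S_x$ is determined by membership of the *test points* $\beta_j+i$, for $0\le j\le t$ and $0\le i<M$. If $S_x$ is nonempty, it contains a test point.

**(F2)** Restrict $x$ to one coordinatewise residue class modulo $Q$. Then each cut satisfies $v\beta(x)=u\cdot x+c-\rho$ for a fixed $\rho\in[0,v)$. Moreover, $\beta(x)\bmod M$ is fixed, because $vM\mid Q$.

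**Lemma 6.** The projection $\{x:S_x\ne\emptyset\}$ is $(2a^2,\,4a^2Q)$-simple.

*Proof.* By (F1), $S_x$ is nonempty exactly when, for some cut $\beta$ and some $0\le i<M$, the number $y=\beta(x)+i$ is nonnegative and lies in $S_x$.

On a residue class modulo $Q$, (F2) gives $vy=u\cdot x+c'$ with $|c'|\le3aM$. It also fixes the truth values of all congruences defining $S$. An inequality $u'\cdot x+v'y\le c''$, including the inequality $y\ge0$, becomes
$$(vu'+v'u)\cdot x\le vc''-v'c'.$$
In absolute value, its coefficients are at most $2a^2$ and its constant is at most $4a^2M$. ∎

The next proof uses counting by intervals, as in [5, 21], and decompositions of linear sets, as in [4].

**Lemma 7.** There is an absolute integer constant $c_0$ such that, for $H=N^{c_0d^3}$, both $\{(x,z):|S_x|=z\}$ and $S^*$ are $(H,H!)$-simple.

*Proof for counting.* Partition the vectors $x$ into cells according to their residues modulo $Q$ and the outcomes of all comparisons between cuts. By (F2), each cell is defined by congruences modulo $Q$ and by inequalities whose data are bounded by $N^{O(1)}$.

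On a cell, the values $\beta_0,\dots,\beta_t$ are given by fixed cuts. There are also fixed sets $C_j\subseteq\mathbb Z/M\mathbb Z$ such that $y\in[\beta_j,\beta_{j+1})$ lies in $S_x$ exactly when $y\bmod M\in C_j$.

If $C_t\ne\emptyset$, then $S_x$ is infinite throughout the cell. Otherwise,
$$|S_x|=\sum_{j<t}\Big(\frac{|C_j|}{M}\big(\beta_{j+1}(x)-\beta_j(x)\big)+e_j\Big).$$
Here $Me_j$ is an integer and $|e_j|\le M$. The error $e_j$ depends only on $C_j$ and on the two endpoints modulo $M$, so it is constant on the cell.

After multiplication by $Q$, the condition $|S_x|=z$ is therefore an integer linear equation with data bounded by $N^{O(d)}$. For $c_0$ large enough, all data are at most $H$, and $Q\mid H!$.

*Proof for the star.* We proceed in four steps.

**Step 1: generators for $S$.** Pass to disjunctive normal form and fix residues. This writes $S$ as a finite union of sets $r+M(\Pi\cap\mathbb Z^d)$, with $r\in[0,M)^d$. Each $\Pi\subseteq\mathbb R_{\ge0}^d$ is a polyhedron defined by integer inequalities with data bounded by $da+3$.

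By Cramer's rule, $\Pi=\operatorname{conv}(V)+\operatorname{cone}(W)$, where $W$ is integral and all entries of $V$ and $W$ are at most $\Delta=d!\,(da+3)^d$. By Carathéodory's theorem, an integer point of $\Pi$ has the form $v+\sum_i\lambda_iw_i$, with $v\in\operatorname{conv}(V)$, $\lambda_i\ge0$, and at most $d$ vectors $w_i\in W$. Subtracting $\sum_i\lfloor\lambda_i\rfloor w_i$ leaves an integer point of $\Pi$ with entries at most $(d+1)\Delta$.

Thus $S=\bigcup_i(b_i+W_i^*)$, where each $b_i$ and each element of $W_i$ lies in $[0,G]^d$, for some $G\le N^{O(d^2)}$. There are at most $2^{N^{O(d^3)}}$ distinct pairs $(b_i,W_i)$.

**Step 2: generators for $S^*$.** Grouping sums by the set $I$ of components that they use gives
$$S^*=\bigcup_I\Big(\sum_{i\in I}b_i+\Big(\bigcup_{i\in I}(\{b_i\}\cup W_i)\Big)^*\Big).$$
So $S^*$ is a union of sets $b+W^*$ with $W\subseteq[0,G]^d$ and $\|b\|_\infty\le2^{N^{O(d^3)}}$.

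**Step 3: independent generators.** Put $D=d!\,G^d$. Given a point of $b+W^*$, choose its representation $b+\sum_{w\in W}\lambda_ww$ with $(\lambda_w)$ lexicographically least.

The set $W'=\{w:\lambda_w\ge D\}$ is linearly independent. Otherwise, Cramer's rule gives a nonzero integer relation on $W'$ with coefficients of absolute value at most $D$. Adding or subtracting this relation gives a lexicographically smaller nonnegative representation.

Absorb the terms with $w\notin W'$ into the base $b$. The resulting linear set contains the given point and is contained in $b+W^*$. So in Step 2 we may take every $W$ to be linearly independent, with a bound on $b$ of the same form.

**Step 4: back to constraints.** Let $W$ be linearly independent. Choose an invertible $|W|\times|W|$ submatrix of the matrix with columns $W$, and let its determinant be $\pm\delta$, where $1\le\delta\le D$. Cramer's rule gives integer linear forms $\ell_w$, with coefficients bounded by $D$, such that $p\in b+W^*$ exactly when
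$$\ell_w(p-b)\ge0\ \text{ and }\ \delta\mid\ell_w(p-b)\ \text{ for all }w,\qquad \delta(p-b)=\sum_w\ell_w(p-b)\,w.$$
These conditions have coefficients bounded by $N^{O(d^3)}$ and constants bounded by $2^{N^{O(d^3)}}$. For $c_0$ large enough, the coefficients are at most $H$, the constants are at most $2^H\le H!$, and every $\delta$ divides $H!$. ∎

### 3.2 Bounds for formulas

We may assume that the result variables $z$ and $\bar z$ of each operator are fresh and distinct. This is arranged by adding existential variables and equalities. The Boolean rule and Lemmas 6 and 7 then assign an explicit pair $(a,M)$ to each subformula, computed from its syntax.

**Proposition 8.** There is an absolute constant $c$ such that, in a formula of length $n$, the pair assigned to a subformula of depth $j$ satisfies
$$a\le E_{j+2}(cn),\qquad M\le E_{j+3}(cn).$$

*Proof.* Define the *weight* of $(a,M)$ as $\omega=\max(2,a,\log_2M)$. Atoms have weight $2^{O(n)}$.

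A connective or an ordinary quantifier raises the largest weight of its arguments to at most the fourth power. For counting and stars we have $N\le2^{2\omega^2}$ and $d\le n$, so the new weight is at most $H^2\le2^{O(n^3)\omega^2}$.

Let $\omega_j$ be the largest weight of a subformula of depth at most $j$. Every branch of the syntax tree has at most $n$ nodes, so
$$\omega_0\le2^{O(n)4^n},\qquad \omega_{j+1}\le2^{O(n^3)4^n\omega_j^2}.$$
Choose $c_1$ so that $E_2(c_1n)$ bounds both $\omega_0$ and the factor $O(n^3)4^n$. We have $E_h(m)^3\le E_h(m+2)$ for $h\ge2$. Induction on $j$ now gives $\omega_j\le E_{j+2}(c_1n+2j)$. Since $j\le n$, the result follows. ∎

### 3.3 The decision procedure

Let the input sentence have length $n$ and depth $k$, and put $U=E_{k+2}(cn)$. An alternating machine receives a subformula, values for its free variables, and a claimed truth value. It verifies the claim as follows.

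**Atoms and connectives.** Evaluate an atom directly. At a connective, guess the truth values of its arguments and check that they yield the claimed value. Then universally choose an argument and verify its guessed value.

**Quantifiers.** Consider $\exists y\,\varphi(x,y)$. The pair assigned to $\varphi$ has $a\le U$ and $M\le2^U$. By (F1), if there is a witness, then there is one of size at most
$$nU\|x\|_\infty+U+2^{U+1}.$$
Choose $y$ within this bound, existentially for a claim of truth and universally for a claim of falsity. Recurse on $\varphi$. Treat $\forall$ dually.

**Counting.** In $z=\#y\,\varphi(x,y)$, the formula $\varphi$ has depth at most $k-1$. So its pair satisfies the stronger bound $a,M\le U$, and the machine can compute this pair.

List all test points. There are at most $U^{O(n)}$ of them. Guess the truth value of $\varphi$ at each one. Using (F1), compute the resulting count, which may be infinite, and check it against the claim. Then universally choose one test point and verify its guessed value.

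**Stars.** We use the argument of Eisenbrand and Shmonin [7]. If $\bar z\in S^*$, then
$$\bar z=\sum_{i=1}^t\lambda_i\bar y_i,\qquad \bar y_i\in S\setminus\{0\},\quad\lambda_i\ge1,\quad t\le\sum_j\log_2(z_j+1).$$
To see this, take $t$ minimal. Every subset sum of the $\bar y_i$ is coordinatewise at most $\bar z$. If $2^t>\prod_j(z_j+1)$, two different subsets have the same sum. Removing their intersection leaves two disjoint nonempty subsets with the same sum. Shifting multiplicity from one to the other eliminates a summand, contradicting minimality.

For a claim of truth, guess a decomposition of $\bar z$ into at most this many nonzero vectors with positive multiplicities. Universally choose one of the vectors and verify that it lies in $S$. For a claim of falsity, choose the decomposition universally, choose a vector existentially, and verify that it does not lie in $S$.

**Resources.** Each recursive call descends the syntax tree, uses a bounded number of alternations, and increases bit lengths by $O(U)$. All values of variables therefore have $O(nU)$ bits. The machine makes $O(n)$ alternations and runs in time
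$$U^{O(n)}\le E_{k+2}(O(n)).$$
The constants do not depend on $k$. This gives membership in $\mathcal A_{k+2}$ for fixed $k$, and in Tower in general. Theorem A is proved. ∎

**Corollary 9.** For every $k$, there is a formula of length $2^{O(k)}$, using either operator alone, such that every equivalent Presburger formula has length $\Omega(E_k(1))$.

*Proof.* Proposition 4 defines an interval $[0,B]$ with $B\ge E_{k+3}(1)$. An $(a,M)$-simple subset of $\mathbb N$ is periodic above $M$, so a finite one is contained in $[0,M]$. By Proposition 8, a Presburger formula of length $n$ defining $[0,B]$ must satisfy $B\le E_3(cn)$. ∎

## 4. One balance function: proof of Theorem B

### 4.1 Defining all recursively enumerable sets

Write $x\lhd y$ if $x\ge1$ and $y=2^ix$ for some $i\ge0$. The following lemma is essentially due to Pheidas [17]. We include a proof.

**Lemma 10.** Every recursively enumerable subset of $\mathbb N^d$ is a projection of the solution set of a system of linear equations and constraints $x_j\lhd y_j$.

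*Proof.* Every recursively enumerable set is Diophantine [15], so it suffices to define multiplication. Inequalities can be expressed with slack variables. The condition $1\lhd P$ says that $P$ is a power of two. For such $P$,
$$y=Px\iff(2x+1)\lhd(2y+P)\ \wedge\ (4x+1)\lhd(4y+P). \tag{2}$$
The forward direction is clear. Conversely, suppose that $2y+P=2^i(2x+1)$ and $4y+P=2^j(4x+1)$. Then
$$P=2^{i+1}(2x+1)-2^j(4x+1).$$
If $j>i$, this is not positive. If $j<i$, then $P/2^j$ is an odd integer greater than one. So $i=j$, which gives $P=2^i$ and $y=Px$.

Now $z=xy$ holds exactly when there are powers of two $P,Q,R$ and numbers $g,h,g',h'$ with
$$x\le Q,\qquad P\ge Qy+z+2,$$
$$(P-1)g=R-1,\qquad (P-1)h=(R-1)y,$$
$$g=x+(P-1)g',\qquad h=z+(P-1)h'.$$
All these products can be expressed using (2).

The conditions imply $h=gy$, and hence $z\equiv xy\pmod{P-1}$. Both $z$ and $xy$ are less than $P-1$, so $z=xy$.

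Conversely, suppose that $z=xy$. Choose $Q$ and then $P$ large enough, and take $R=P^x$, $\ g=\sum_{i<x}P^i$ and $h=gy$. Then $g\ge x$ and $g\equiv x\pmod{P-1}$, so suitable $g'$ and $h'$ exist. ∎

It remains to enforce the constraints $x_j\lhd y_j$, for $0\le j<J$, simultaneously with one function $b$ and its sum $s$. Regard all variables of the system as numeric constants. Assert the linear equations and the inequalities $1\le x_j\le y_j$. For $t\in\mathbb N$, define
$$f(t)=\big|\{\alpha:b(\alpha)\le t<2b(\alpha)\}\big|,\qquad g(t)=\sum_{j:\ x_j\le t<y_j}2^j.$$
We add two conditions:
$$f(t)\le g(t)\ \text{ for all }t, \tag{3}$$
$$s+\sum_j2^jx_j=\sum_j2^jy_j. \tag{4}$$

**Condition (3) is expressible in SL.** We have $f(0)=0$. At the least $t$ violating (3), either $f$ increases or $g$ decreases. So $t$ is either some $y_j$ or the balance of an address counted by $f(t)$. Also, $g(t)<2^J$. Hence (3) is equivalent to the conjunction, over $1\le m\le2^J$, of the following statements:

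> For all distinct addresses $\alpha_1,\dots,\alpha_m$, and each term $t$ among $b(\alpha_1),\dots,b(\alpha_m),y_0,\dots,y_{J-1}$: if $b(\alpha_i)\le t<2b(\alpha_i)$ for all $i$, then $g(t)\ge m$.

The condition $g(t)\ge m$ is a Boolean combination of comparisons of $t$ with constants. So this is a universal SL sentence.

**Every model satisfies $x_j\lhd y_j$.** The interval $[b(\alpha),2b(\alpha))$ has $b(\alpha)$ elements, so $\sum_tf(t)=s$. By (4), also $\sum_tg(t)=s$. Together with (3), this forces $f=g$.

For $t\ge1$, let $\nu(t)$ be the number of addresses with balance $t$, and read $\nu(t/2)$ as $0$ when $t$ is odd. Taking differences in $f=g$ gives
$$\nu(t)-\nu(t/2)=\sum_{j:\,x_j=t}2^j-\sum_{j:\,y_j=t}2^j.$$
Fix an odd number $o$, and sum over $t=o,2o,4o,\dots$. The left side telescopes to zero. Therefore
$$\sum_{j:\ x_j\text{ has odd part }o}2^j\ =\sum_{j:\ y_j\text{ has odd part }o}2^j.$$
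By uniqueness of binary expansions, the two index sets are equal. So $x_j$ and $y_j$ have the same odd part for each $j$. Since $x_j\le y_j$, we get $x_j\lhd y_j$.

**Every solution extends to a model.** Suppose that $y_j=2^{n_j}x_j$. For each $j$ and each $0\le i<n_j$, create $2^j$ addresses with balance $2^ix_j$. Then $f=g$, so (3) and (4) hold.

This proves that every recursively enumerable set is defined as claimed. Taking a nonrecursive $X\subseteq\mathbb N$ and adding the conjunct $c_1=n$ proves undecidability. ∎

### 4.2 Decidability without addition

Let the sentence have $d$ numeric constants, and let $K\ge1$ bound its numerals. Take a model and delete all unnamed addresses with balance zero. This preserves both the sum and the universal sentence.

If more than $K+d+2$ unnamed addresses remain, keep exactly $K+d+2$ of them. Let $s'$ be the new sum, and let $m$ be the maximum of $K$ and all surviving balances. Then
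$$s\ge s'\ge m+d+1.$$
There are at least $d$ integers strictly between $m$ and $s'$. So we can reassign the constants by a strictly order-preserving map that fixes $[0,m]$ and sends $s$ to $s'$. Every atom keeps its truth value on the surviving addresses.

Thus a satisfiable sentence has a model with a computably bounded number of addresses. For each number of addresses, satisfiability is expressible in Presburger arithmetic. ∎

### 4.3 Decidability without order

Write the sentence as $\forall\alpha_1\dots\alpha_r\,\theta$, with $r\ge1$ and $\theta$ quantifier-free. Fix a model, and keep its constants, its sum and its named addresses fixed. We first bound the number of distinct balances needed.

Consider all assignments of the variables to named addresses or to $r$ distinct formal unnamed addresses, the latter having unknown balances $v_1,\dots,v_r$. Under each assignment, each numeric atom becomes a linear equation in these unknowns. Let $\mathcal E$ be the set of these equations that have a nonzero coefficient. We can compute a bound $e\ge\max(1,|\mathcal E|)$ from the sentence.

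Call a tuple *generic* if it satisfies no equation in $\mathcal E$. Each instance of $\theta$ has the same truth value on all generic tuples.

Let $V$ be the set of balances of the unnamed addresses, and suppose that
$$|V|>D:=r\,(r+1)!\,e+r^2.$$
An equation with a nonzero coefficient has at most $|V|^{r-1}$ solutions in $V^r$. So $V^r$ contains a generic tuple with distinct entries. This tuple is realized in the model. Hence all instances of $\theta$ are true on all generic tuples.

Let $W\ge|V|-1$ be the total balance of the unnamed addresses. Choose integers $v_1,\dots,v_r\in[0,W/r]$ and put $v_{r+1}=W-\sum_{i\le r}v_i$. We want any $r$ of these $r+1$ numbers, in any order, to form a generic tuple.

This requires avoiding at most $(r+1)!\,e$ equations. Each omits one of the $r+1$ unknowns, so it retains a nonzero coefficient after we substitute for $v_{r+1}$. Since $\lfloor W/r\rfloor+1>(r+1)!\,e$, the same counting argument gives a suitable choice. Replace the unnamed addresses by $r+1$ addresses with these balances. The sum is unchanged, and the result is a model.

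A satisfiable sentence therefore has a model whose unnamed addresses take at most $D$ balance values $v_i$. Guess the equalities between named addresses and the number of these values. For each value, guess either its exact multiplicity $n_i<r$, or that its multiplicity is at least $r$. The universal sentence becomes a Boolean combination of linear equations.

The sum condition says that $s$ is the total of the named balances plus $\sum_iu_i$. Here $u_i=n_iv_i$ in the first case, and $u_i=rv_i+u_i'$ with $v_i\mid u_i'$ in the second. We obtain an existential sentence over $\mathbb N$ with addition and divisibility. Truth of such sentences is decidable, by Bel'tyukov [2] and Lipshitz [14]. ∎

## 5. The pointwise fragment is maximal: proof of Theorem C

Put $R_x=\{y:R(x,y)\}$. Each section $R_x$, and each set $\{x':R_{x'}=R_x\}$, is Presburger-definable. So $R$ is a finite union of products of Presburger sets exactly when it has finitely many distinct sections.

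**Finitely many sections.** Each $R$-atom can then be rewritten using pointwise atoms. We decide pointwise SL by reduction to stars, as in [18].

The *type* of an address records which of the sentence's single-address Presburger formulas it satisfies. Let $r$ be the number of address quantifiers. The truth of the sentence depends only on

- the truth values of the ground atoms;
- the types of the named addresses and the equalities between them;
- the number of unnamed addresses of each type, capped at $r$.

There are finitely many possibilities for these data. For a type $\tau$, the possible pairs consisting of the number and the total balance vector of its unnamed addresses form the set
$$\{(1,\bar v):\bar v\text{ has type }\tau\}^*.$$
So the realizability of each possibility is expressed by a sentence of depth one, and is decidable.

**Infinitely many sections.** We show that $\mathrm{SL}(R)$ can express equality of balances at different addresses.

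Write $R$ as a Boolean combination of $t$ inequalities and of congruences modulo some $M$. The vectors $x$ that are lexicographically least among those with their section form an infinite Presburger set. This set contains a progression $x_i=x_0+iw$ with $w\ne0$. Replacing $w$ by $Mw$, we may assume that all $x_i$ are congruent modulo $M$.

The sections $R_{x_i}$ are pairwise distinct. Let $y_j$ be the lexicographically least vector on which $R_{x_j}$ and $R_{x_{j+1}}$ differ. The maps $i\mapsto x_i$ and $j\mapsto y_j$ are Presburger-definable. So is the relation
$$Z(i,j)\iff\text{exactly one of }R(x_i,y_j)\text{ and }R(x_{i+1},y_j)\text{ holds}.$$
By construction, $Z(j,j)$ always holds. For fixed $j$, each of the $t$ inequalities changes truth value at most once as $i$ increases. Hence $Z(i,j)$ holds for at most $t$ values of $i$.

A linear subset of $\mathbb N^2$ with two independent generators contains arbitrarily many points with the same second coordinate. Every linear component of $Z$ therefore lies on a line. Cover $Z$ by $H$ lines, and choose a positive integer $K$ exceeding $|c|$ for each of these lines that has the form $i-j=c$. Then
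$$i=j\iff\bigwedge_{h=0}^H Z(Ki+h,\,Kj+h). \tag{5}$$
The forward direction is clear. For the converse, two of the $H+1$ points lie on the same covering line. That line has slope one and offset $c=K(i-j)$. Since $|c|<K$, we get $i=j$.

By (5), equality is a Boolean combination of atoms $R(f(i),g(j))$, where $f$ and $g$ are Presburger-definable functions. Pointwise constraints can store the coordinates of each $f(b(\alpha))$ and $g(b(\alpha))$ in additional balance functions. So $\mathrm{SL}(R)$ can assert that $b$ is constant.

Take two further balance functions $e$ and $b'$, and assert that every address satisfies
$$\big(e(\alpha)=0\wedge b'(\alpha)=0\big)\ \vee\ \big(e(\alpha)=1\wedge b'(\alpha)=b(\alpha)\big).$$
For a named address $a_0$, the sums then satisfy $s_{b'}=b(a_0)\cdot s_e$, as in [19]. Any pair of factors can be realized on any sufficiently large address set. Using fresh functions for each product, we can encode every Diophantine equation. Satisfiability is therefore undecidable [15]. ∎
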